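# Matching the Gram–Schmidt Walk Design in Clinical Trials with Sequential Enrollment

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a randomization design for trials in which each subject must be assigned on arrival. For every $\epsilon>0$ and every sequence of covariate vectors in the unit ball, collected as the rows of $X$, the assignments $Z_i\in\{-1,1\}$ have mean zero and satisfy
$$\operatorname{cov}(Z)\preceq\{(1+\epsilon)^{-1}I+\lambda^{-1}XX^\top\}^{-1},\qquad \lambda=1/\epsilon+100,$$
at every sample size and in every dimension. The Gram–Schmidt Walk design, which must see all covariates in advance, has $\lambda=1/\epsilon+1$, and no design guarantees a smaller value. This answers, up to the additive constant, the question of whether that design has a sequential counterpart. Earlier sequential bounds multiply the entire right-hand side by a constant or logarithmic factor, which can cancel the gain from the covariates. Our design takes linear time and has sub-Gaussian tails, and the variance bound extends to unequal allocation and several arms. We also show that its efficiency gain can be estimated from external data before the trial begins.

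## 1 Introduction

Baseline covariates can improve the precision of a randomized trial through the analysis or through the assignment of treatments. In clinical trials, subjects usually arrive one at a time and must be assigned before later subjects are seen. The biased coin [6] and minimization [18] were developed for this setting. Balancing comes with a risk, which Efron [6] called accidental bias. A design that balances the measured covariates can increase the variance of the treatment effect estimator when the outcome depends on something else.

When all covariates are known in advance, this trade-off is well understood. Let $X$ have rows $x_1,\ldots,x_n\in\mathbb R^d$ with $\|x_i\|\le1$, and let $Z_i\in\{-1,1\}$ be the assignments. Building on [4], Harshaw, Sävje, Spielman and Zhang [10] showed that their Gram–Schmidt Walk design satisfies $EZ_i=0$ and
$$\operatorname{var}\Big(\sum_{i=1}^n y_iZ_i\Big)\le(1+\epsilon)\|y-X\beta\|^2+\lambda\|\beta\|^2\quad\text{for all }y\in\mathbb R^n,\ \beta\in\mathbb R^d,\tag{1}$$
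with $\lambda=1/\epsilon+1$. Here $\epsilon>0$ is chosen by the investigator, and their robustness parameter is $1/(1+\epsilon)$. An unadjusted analysis then has nearly the variance of a regression-adjusted one, and it never loses more than a factor $1+\epsilon$ to independent coin flips. They left open whether the design can be extended to sequential enrollment.

Two lines of work bear on this question. The first is online vector balancing. Arbour et al. [3] turned the self-balancing walk of Alweiss, Liu and Sawhney [2] into a sequential design whose bounds lose a logarithmic factor. Kulkarni, Reis and Rothvoss [12] removed the logarithm from the vector balancing bound, and Aden-Ali [1] did so with a linear-time algorithm. Relaxations in which the assignments need not be signs are treated in [5, 14]. Applied to the augmented covariates of [10], the results of [1, 12] give (1) with the right-hand side multiplied by an absolute constant well above one. That constant matters in practice. In the Covid-19 data of Li, Li and Luedtke [13], full adjustment for several covariates gave estimated relative efficiencies between 0.89 and 0.94, so a factor of 1.13 would erase the gain.

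The second line modifies covariate-adaptive randomization to remove variance inflation, or the shift in unbalanced covariates that arises under unequal allocation [7, 19, 20]. These results are asymptotic and treat the covariates as a random sample. We know of no earlier sequential design for which (1) has been proved with $\epsilon$ small and $\lambda$ free of $n$ and $d$.

Li, Li and Luedtke [13] evaluate efficiency under the sharp null. The gain from covariates is then a ratio of residual to total variance, which depends only on covariates and control outcomes and can be learned before the trial. They use this functional to assess an analysis. We use inequality (1), which has a similar form, as a specification for the randomization. With the outcomes held fixed, we split them into a fitted part and a residual and build a reversible Markov chain that controls both at once.

We obtain four results:

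1. a sequential design that satisfies (1) with $\lambda=1/\epsilon+100$, uses $O(d)$ operations per subject, and does not need to know $n$;
2. a sub-Gaussian bound of the same form for this design;
3. extensions of the variance bound to arbitrary allocation probabilities and to several arms; and
4. a finite-sample upper confidence bound for the variance of the future trial, computed from external data, together with a limit theorem showing that the design attains the relative efficiencies of [13].

Section 2 reviews the link between (1) and relative efficiency. Section 3 constructs the design for equal allocation, and Section 4 treats unequal allocation. Section 5 concerns external data, and Section 6 discusses what remains open. Proofs are in the appendix.

## 2 Review of design-based efficiency and its relevance to sequential trials

### 2.1 Sequential designs and the unadjusted estimator

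Subject $i$ has covariate vector $x_i$ and potential outcomes $Y_i(1)$ and $Y_i(0)$. We observe $Y_i=Y_i(1)$ if $Z_i=1$ and $Y_i=Y_i(0)$ if $Z_i=-1$. A design is *sequential* if $Z_i$ is a function of $x_1,\ldots,x_i$ and of random numbers generated by the design. The following condition is in force throughout.

**Condition A1.** The covariates satisfy $\|x_i\|\le1$. The covariates and potential outcomes are either fixed or independent of the design's random numbers.

In Sections 3 and 4 we condition on the covariates and potential outcomes. They may be arbitrary and may arrive in any order.

Put $\mu_i=\{Y_i(1)+Y_i(0)\}/2$ and $\tau_i=Y_i(1)-Y_i(0)$. The Horvitz–Thompson estimator is
$$\hat\psi=\frac2n\sum_{i=1}^nZ_iY_i=\frac1n\sum_{i=1}^n\tau_i+\frac2n\sum_{i=1}^n\mu_iZ_i.\tag{2}$$
If $EZ_i=0$, it is unbiased for the sample average treatment effect, and (1) with $y=\mu$ bounds its variance. Minimizing over $\beta$ shows that (1) is equivalent to the matrix inequality in the abstract. Two special cases are
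$$\operatorname{cov}(Z)\preceq(1+\epsilon)I\quad\text{(robustness)},\qquad\operatorname{cov}(X^\top Z)\preceq\lambda I\quad\text{(balance)}.$$

### 2.2 Relative efficiency under the sharp null

Suppose that subjects are sampled independently, that the sharp null $Y(1)=Y(0)=Y$ holds, and that the outcome and baseline variables $(Y,W)$ have law $P$. Under simple randomization the difference in means has asymptotic variance $4\operatorname{var}_P(Y)/n$. Relative to it, the linearly adjusted and fully adjusted estimators have efficiencies [13, Lemma 1]
$$\phi_m(P)=\frac{\min_{\alpha,\beta}E_P(Y-\alpha-\beta^\top W)^2}{\operatorname{var}_P(Y)},\qquad\phi_a(P)=\frac{E_P\operatorname{var}_P(Y\mid W)}{\operatorname{var}_P(Y)}.$$
Under local alternatives, these are ratios of required sample sizes.

Inequality (1) gives a comparable functional for a design, even though each assignment depends on the whole covariate history. Let $x_i=x(W_i)$ for a feature map $x$ into the unit ball. Averaging (1) over the subjects gives
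$$\frac{n\operatorname{var}(\hat\psi)}{4\operatorname{var}_P(Y)}\le\inf_\beta\frac{(1+\epsilon)E_P\{Y-\beta^\top x(W)\}^2+\lambda\|\beta\|^2/n}{\operatorname{var}_P(Y)}.\tag{3}$$
If $x(W)$ is a multiple of $(1,W)$, the right-hand side tends to $\phi_m(P)$ when $\epsilon\to0$ and $\lambda=o(n)$. This is why the coefficient of the residual in (1) must be allowed to approach one.

## 3 When the allocation is equal

### 3.1 Framework of reversible walks

Fix $h>0$ and let $\rho$ be the $N(0,h^{-1}I_d)$ density. A *walk with precision $h$* starts at $S_0\sim\rho$ and moves by
$$S_i=S_{i-1}+\delta_ix_i,\qquad\delta_i\in\{-1,0,1\},$$
where $\Pr(\delta_i=\delta\mid S_0,\delta_1,\ldots,\delta_{i-1})=p_i(S_{i-1},\delta)$. The starting point can be viewed as the imbalance inherited from a fictitious earlier cohort. Keeping a Gaussian law exactly invariant in this way is an idea of Liu, Sah and Sawhney [14]. We impose two conditions, for all $i$, $s$ and $\delta$.

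**Condition B1.** $\rho(s)\,p_i(s,\delta)=\rho(s+\delta x_i)\,p_i(s+\delta x_i,-\delta)$.

**Condition B2.** There are bounded measurable functions $a_i$ such that
$$\sum_\delta p_i(s,\delta)a_i(s,\delta)=0,\qquad a_i(s,\delta)-a_i(s+\delta x_i,-\delta)=\delta.$$

Condition B1 is detailed balance. Condition B2 splits each step into a forward and a backward martingale increment, in the spirit of Lyons and Zheng [16]; see [17] for a discrete-time version. The split leaves no remainder, although the transition rule changes with every subject.

**Lemma 1.** *Under Conditions B1 and B2, $S_i\sim\rho$ and $E\delta_i=0$ for all $i$. If $y=r+X\beta$, then*
$$E\Big(\sum_{i=1}^ny_i\delta_i\Big)^2\le\sum_{i=1}^n4r_i^2\,E\,a_i(S_{i-1},\delta_i)^2+\frac4h\|\beta\|^2.\tag{4}$$
*For any real $c_1,\ldots,c_n$,*
$$E\exp\Big(\sum_{i=1}^n\big[y_i\delta_i+c_i1\{\delta_i=0\}\big]\Big)\le e^{2\|\beta\|^2/h}\prod_{i=1}^n\sup_{s,\pm}\sum_\delta p_i(s,\delta)\,e^{\pm2r_ia_i(s,\delta)+c_i1\{\delta=0\}}.\tag{5}$$

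To obtain (1) from (4), we need a walk that almost always moves and whose steps split almost evenly, so that $|a_i|\approx1/2$.

### 3.2 The main walk

Consider a subject with covariate vector $x$, and drop the index $i$. Put $k=h\|x\|^2$ and $t=t(s)=h\,s^\top x$, and define
$$v(s)=\frac{\rho(s)}{2e^{-k}+2e^{k/2}\cosh t(s)},\qquad p(s,\pm1)=\frac{v(s)+v(s\pm x)}{\rho(s)}.$$
Since $\rho(s\pm x)/\rho(s)=e^{\mp t-k/2}$ and $t(s\pm x)=t\pm k$, this reads
$$p(s,\pm1)=\frac1{2e^{-k}+2e^{k/2}\cosh t}+\frac1{1+2e^{\pm t-k/2}+e^{\pm2t+2k}}.\tag{6}$$
Set $p(s,0)=1-p(s,1)-p(s,-1)$, and let
$$a(s,\pm1)=\pm\frac{v(s)}{v(s)+v(s\pm x)},\qquad a(s,0)=0.$$
For small $h$, the rule (6) is close to a logistic biased coin that leans against the current imbalance.

**Lemma 2.** *Let $h>0$ and $L=1+(h+h^2)/4$. Then $0\le p(s,0)\le3h^2/4$, and the main walk satisfies Conditions B1 and B2. Moreover,*
$$a(s,1)-a(s,-1)\le L,\qquad4E\,a_i(S_{i-1},\delta_i)^2\le L\Pr(\delta_i\ne0).$$

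Zero steps cannot be avoided altogether, because a parity obstruction prevents a walk with steps $\pm x$, $x\neq0$, from preserving a Gaussian law [14]. The function $v$ is chosen to make their probability of order $h^2$, which is negligible next to $L-1\approx h/4$.

### 3.3 The reserve

A subject for whom the main walk takes a zero step is *deferred* to a second procedure, the reserve, which assigns a sign immediately. The reserve consists of three walks with precision 1, each using the Metropolis probabilities
$$p(s,\pm1)=\tfrac13\min\big\{1,\ e^{\mp s^\top x-\|x\|^2/2}\big\}.\tag{7}$$
The idea of coupling three Gaussian walks so that their steps add up to a sign is, as far as we know, due to Aden-Ali [1]. We give a full proof because we need bounds in the form (1).

**Lemma 3.** *The three walks can be coupled sequentially so that their $i$th steps always sum to some $Z_i'\in\{-1,1\}$. These signs have mean zero, and for $y=r+X\beta$,*
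$$E\Big(\sum_iy_iZ_i'\Big)^2\le6\|r\|^2+36\|\beta\|^2,\qquad E\exp\Big(\sum_iy_iZ_i'\Big)\le\exp\Big(\frac{9\|r\|^2+36\|\beta\|^2}2\Big).$$

### 3.4 The design and its guarantee

Given $\epsilon>0$, let $h>0$ solve $\epsilon=h/4+4h^2$. Run the main walk with precision $h$ on all subjects. If $\delta_i\ne0$, set $Z_i=\delta_i$. Otherwise let $Z_i$ be the sign produced by the reserve, which sees only the deferred subjects and uses its own random numbers. Appendix C gives pseudocode.

**Theorem 1.** *Let $\epsilon>0$ and $\lambda=1/\epsilon+100$. Under Condition A1, the design has $EZ_i=0$ for all $i$. For all $n$, $y\in\mathbb R^n$ and $\beta\in\mathbb R^d$,*
$$\operatorname{var}\Big(\sum_{i=1}^ny_iZ_i\Big)\le(1+\epsilon)\|y-X\beta\|^2+\lambda\|\beta\|^2,$$
$$E\exp\Big(\sum_{i=1}^ny_iZ_i\Big)\le\exp\Big[\tfrac12\big\{(1+\epsilon)^2\|y-X\beta\|^2+\lambda\|\beta\|^2\big\}\Big].$$

To compare with the Gram–Schmidt Walk, write $r=y-X\beta$ and take $\epsilon=\|\beta\|/\|r\|$. The sequential and non-sequential variance bounds become
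$$\|r\|^2+2\|r\|\|\beta\|+100\|\beta\|^2\qquad\text{and}\qquad\|r\|^2+2\|r\|\|\beta\|+\|\beta\|^2.$$
When $\|r\|$ is of order $\sqrt n$ and $\beta$ is fixed, they agree in both the term of order $n$ and the term of order $\sqrt n$.

By (2) and Chernoff's bound, the second inequality of Theorem 1 gives
$$\Pr\Big(\Big|\hat\psi-\frac1n\sum_i\tau_i\Big|\ge u\Big)\le2e^{-n^2u^2/(8V)},\qquad V=\min_\beta\big\{(1+\epsilon)^2\|\mu-X\beta\|^2+\lambda\|\beta\|^2\big\}.$$

The following elementary bounds show that only the additive constant in $\lambda$ can be improved. They also show that the order $1/\epsilon$ is forced by a single constant covariate.

**Theorem 2.** *Consider any design, sequential or not, with $EZ_i=0$.*

1. *If the $x_i$ are orthonormal and (1) holds, then $\lambda\ge1/\epsilon+1$.*
2. *If $n=\lceil1/(2\epsilon)\rceil$ and $\operatorname{cov}(Z)\preceq(1+\epsilon)I$, then $\operatorname{var}(\sum_iZ_i)\ge1/(4\epsilon)$.*

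**Remark 1.** If deferred subjects are simply assigned by a fair coin, the proof gives the variance bound $L\|r\|^2+4\|\beta\|^2/h+3h^2\|y\|^2/4$. The reserve removes the last term, which grows with $n$ even when $r=0$.

## 4 When the allocation is unequal

We combine independent copies of the design through the digit-by-digit rounding of Lovász, Spencer and Vesztergombi [15]. The allocation probabilities are met exactly for every subject, so no covariate is systematically shifted between the arms.

**Theorem 3.** *Let $\epsilon>0$ and $\lambda=1/\epsilon+100$, and suppose that Condition A1 holds.*

1. *Let $\pi_i\in[0,1]$ be fixed numbers, with $\pi_i$ revealed together with $x_i$. There is a sequential design with assignments $A_i\in\{0,1\}$ such that $EA_i=\pi_i$ and, whenever $y=r+X\beta$,*
$$\operatorname{var}\Big(\sum_{i=1}^ny_iA_i\Big)\le(1+\epsilon)\sum_{i=1}^n\pi_i(1-\pi_i)r_i^2+\frac\lambda2\|\beta\|^2.$$
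2. *Let $\pi_1,\ldots,\pi_K>0$ be target probabilities for $K$ arms. There is a sequential design with $\Pr(A_i=l)=\pi_l$ such that, whenever $y_{il}=r_{il}+\beta_l^\top x_i$,*
$$\operatorname{var}\Big(\sum_{i=1}^ny_{i,A_i}\Big)\le(1+\epsilon)\sum_{i=1}^n\operatorname{var}(r_{i,A_i})+\frac{(K-1)\lambda}2\max_{l,l'}\|\beta_l-\beta_{l'}\|^2.$$

In both parts, the first term is $1+\epsilon$ times the variance that independent assignment would give to the residuals.

## 5 Estimating the efficiency gain from external data

We return to equal allocation and the design of Theorem 1. The bound (3) depends on $P$ only through means of observable quantities. It can therefore be estimated under the identification condition of [13].

**Condition A2.** The external observations $(Y,W)$ and the subjects of the future trial are independent draws from the same law $P$, and the sharp null holds in the trial.

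Fit a coefficient vector $\hat\beta$ by any method on one part of the external data. Let $\hat R$ be the average of $\{Y-\hat\beta^\top x(W)\}^2$ over $m$ further external observations.

**Theorem 4.** *Suppose that Conditions A1 and A2 hold and that $|Y|\le b$. Put $U=\hat R+(b+\|\hat\beta\|)^2\{\log(1/\alpha)/(2m)\}^{1/2}$. With probability at least $1-\alpha$ over the external data, the future trial satisfies*
$$n\operatorname{var}(\hat\psi)\le4(1+\epsilon)U+4(1/\epsilon+100)\|\hat\beta\|^2/n$$
*simultaneously for all $n$ and all $\epsilon>0$.*

Both $n$ and $\epsilon$ may thus be chosen after seeing the external data. The bound is smallest at $\epsilon=\|\hat\beta\|/\sqrt{nU}$.

We next identify the limiting variance, without assuming the sharp null or a correct linear model.

**Condition C1.** The triples $(W_i,Y_i(0),Y_i(1))$ are iid, with square-integrable outcomes. The trial of size $n$ uses a feature map $x^{(n)}$ into the unit ball of $\mathbb R^{d_n}$ and a parameter $\epsilon_n$ with $n\epsilon_n\to\infty$ and $n\epsilon_n^3\to0$.

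**Condition C2.** There is a square-integrable $g(W)$ such that $E[\{\mu-g(W)\}x^{(n)}(W)]=0$ for all $n$. There are also vectors $\beta_n$ with $E\{g(W)-\beta_n^\top x^{(n)}(W)\}^2\to0$ and $\|\beta_n\|^2=o(n\epsilon_n)$.

**Theorem 5.** *Under Conditions A1, C1 and C2,*
$$\sqrt n(\hat\psi-E\tau)\xrightarrow{d}N\big(0,\ \operatorname{var}(\tau)+4E\{\mu-g(W)\}^2\big).$$
*If one feature equals a fixed nonzero constant, the difference in means has the same limit.*

Two choices of features are of particular interest.

*Linear features.* If $W$ is bounded and $x^{(n)}(W)$ is a fixed multiple of $(1,W)$, Condition C2 holds with $g$ the least squares projection of $\mu$. The relative efficiency under the sharp null is then $\phi_m(P)$. Zhang [20] obtains a limiting variance of this projection form for a different procedure.

*Dense features.* Let $x^{(n)}=(2^{-j/2}f_j)_{j\le n}$, where $|f_j|\le1$ and the $f_j$ span a dense subspace of $L^2(P_W)$. Condition C2 holds with $g=E(\mu\mid W)$, by letting $\|\beta_n\|$ grow slowly enough. The limiting variance is the semiparametric efficiency bound [8], and the relative efficiency under the sharp null is $\phi_a(P)$.

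In both cases the estimators and confidence sets of [13], under the conditions given there, measure the gain from our design with no modification.

## 6 Discussion

Sequential enrollment costs at most an additive constant in the penalty $\lambda$ of the balance–robustness trade-off. An unadjusted analysis can therefore obtain the gain of covariate adjustment in a trial that enrolls one subject at a time, with a guarantee that holds for every sample size and every ordering of the subjects.

We fall short of the Gram–Schmidt Walk in two respects. We have not determined whether a sequential design can achieve exactly $\lambda=1/\epsilon+1$, and we have not optimized the constant 100. Our sub-Gaussian bound also has $(1+\epsilon)^2$ where the bound of [10] has $1+\epsilon$. We have not studied the design by simulation.

The independence in Condition A1 cannot be dropped. If $d\ge2$ and each new covariate could be chosen as a unit vector orthogonal to the current imbalance, then $\|X^\top Z\|^2=n$ under every design. In practice, enrollment must not depend on earlier assignments or on the state of the walks.

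## Appendix

Appendix A proves the results of Section 3, beginning with two supporting lemmas. Appendix B proves the results of Sections 4 and 5. Appendix C states the design as an algorithm.

## A Proofs of results for equal allocation

### A.1 Supporting lemmas

**Lemma 4 (Probability of a zero step).** *For $t\in\mathbb R$ and $k\ge0$, let*
$$C_0=2e^{-k}+2e^{k/2}\cosh t,\qquad C_\pm=1+2e^{\pm t-k/2}+e^{\pm2t+2k}.$$
*Then $H=1-2/C_0-1/C_+-1/C_-$ satisfies $0\le H\le3k^2/4$.*

*Proof.* Put $q=e^{k/2}\ge1$, $Q=q^2$ and $u=2\cosh t\ge2$. Then $C_0=q(u+2q^{-3})$, and
$$C_+C_-=q^4(u^2-2)+2(q^3+q^{-1})u+q^8+4q^{-2}+1,$$
$$C_+C_--C_+-C_-=2q^3u+q^8+4q^{-2}-1.$$
It follows that
$$\begin{aligned}(u+2q^{-3})C_+C_-H&=(q^8-4q^2+3)u-2q^7+2q^5+4q^3-2q^{-1}-10q^{-3}+8q^{-5}\\&=(Q-1)^2\big\{(Q^2+2Q+3)u+2q^{-5}(4+3Q+Q^2-Q^3-Q^4)\big\}.\end{aligned}$$
The expression in braces is positive, because
$$2q^{-5}(Q^3+Q^4)=2(q+q^3)\le2(Q+Q^2)<(Q^2+2Q+3)u.$$
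Hence $H\ge0$.

For $Q\ge1$ we have $4+3Q+Q^2-Q^3-Q^4\le6\le Q^2+2Q+3$. The expression in braces is therefore at most $(Q^2+2Q+3)(u+2q^{-3})$. The product $C_+C_-$ increases in $u$, so it is at least $(1+2q^{-1}+Q^2)^2$. Using also $Q^2+2Q+3\le\frac32(Q+1)^2$, we obtain
$$H\le\frac32\Big(\frac{Q^2-1}{1+2q^{-1}+Q^2}\Big)^2=\frac32\Big(\frac{\sinh k}{\cosh k+e^{-3k/2}}\Big)^2.$$
It remains to show that the last ratio is at most $k/\sqrt2$ for $k>0$. Power series give
$$\cosh k-\sqrt2\,\frac{\sinh k}k\ge1-\sqrt2+\Big(\frac12-\frac{\sqrt2}6\Big)k^2,$$
and convexity gives $e^{-3k/2}\ge e^{-1}(2-3k/2)$. The sum of the two lower bounds is at least $0.32-0.552k+0.264k^2$. This quadratic has negative discriminant, so it is positive. $\square$

**Lemma 5 (Coupling of three steps).** *Consider three laws on $\{-1,0,1\}$, each with $p_+,p_-\le1/3$ and $p_++p_-\ge1/3$. They have a coupling under which the sum lies in $\{-1,1\}$.*

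*Proof.* For each law, independently draw a label $+1$, $-1$ or $*$ with probabilities $1-3p_-$, $1-3p_+$ and $3(p_++p_-)-1$. Suppose that a coordinate with label $\sigma=\pm1$ equals $\sigma$ with probability $1/3$ and is otherwise zero, and that a coordinate with label $*$ is uniform on $\{-1,0,1\}$. Averaging over the label then recovers the given law.

Order the coordinates so that the stars come last, and draw uniformly from the six vectors in the corresponding row below.

| Labels | Six equally likely vectors |
|---|---|
| $(\sigma_1,\sigma_2,\sigma_3)$ | $(\sigma_1,0,0)$, $(0,\sigma_2,0)$, $(0,0,\sigma_3)$, each twice |
| $(\sigma_1,\sigma_2,*)$ | $(\sigma_1,\sigma_2,-\sigma_1)$, $(\sigma_1,0,0)$, $(0,\sigma_2,0)$, $(0,0,-\sigma_1)$, and $(0,0,\sigma_1)$ twice |
| $(\sigma_1,*,*)$ | $(\sigma_1,1,-1)$, $(\sigma_1,-1,1)$, $(0,\pm1,0)$, $(0,0,\pm1)$ |
| $(*,*,*)$ | $(1,1,-1)$, $(1,-1,1)$, $(-1,1,1)$, $(-1,0,0)$, $(0,-1,0)$, $(0,0,-1)$ |

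In every row each coordinate has the law prescribed by its label, and every vector sums to $\pm1$. $\square$

### A.2 Results in Section 3

*Proof of Lemma 1.* Write $s_i=s_0+\sum_{j\le i}\delta_jx_j$. Applying Condition B1 successively, the joint density of $(S_0,\delta_1,\ldots,\delta_n)$ equals
$$\rho(s_0)\prod_{i=1}^np_i(s_{i-1},\delta_i)=\rho(s_n)\prod_{i=1}^np_i(s_i,-\delta_i).$$
For fixed steps, $s_0\mapsto s_n$ is a translation. Hence $S_n\sim\rho$, and $(S_n,-\delta_n,\ldots,-\delta_1)$ is a walk that uses the rules $p_n,\ldots,p_1$ in that order. In particular, $(S_i,-\delta_i)$ has the same law as $(S_{i-1},\delta_i)$, so $E\delta_i=0$.

Define
$$F=-\beta^\top S_0+\sum_ir_ia_i(S_{i-1},\delta_i),\qquad B=-\beta^\top S_n+\sum_ir_ia_i(S_i,-\delta_i).$$
The second identity in Condition B2 gives
$$F-B=\sum_ir_i\delta_i+\beta^\top(S_n-S_0)=\sum_iy_i\delta_i.$$
By the first identity, $F$ is the terminal value of a martingale that starts at $-\beta^\top S_0$. Likewise, $B$ is the terminal value of a martingale for the reversed walk that starts at $-\beta^\top S_n$. Therefore
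$$EF^2=EB^2=\frac{\|\beta\|^2}h+\sum_ir_i^2E\,a_i(S_{i-1},\delta_i)^2.$$
Inequality (4) follows from $(F-B)^2\le2F^2+2B^2$.

For (5), put $G=\sum_ic_i1\{\delta_i=0\}$, which is unchanged by the reversal. The Cauchy–Schwarz inequality gives
$$Ee^{F-B+G}\le\big(Ee^{2F+G}\big)^{1/2}\big(Ee^{-2B+G}\big)^{1/2}.$$
Condition successively along the walk in the first expectation, and along the reversed walk in the second. Since $Ee^{-2\beta^\top S_0}=Ee^{2\beta^\top S_n}=e^{2\|\beta\|^2/h}$, each expectation is at most the right-hand side of (5). $\square$

*Proof of Lemma 2.* The bounds on $p(s,0)$ follow from Lemma 4, since $k\le h$. Condition B1 holds because
$$\rho(s)p(s,1)=v(s)+v(s+x)=\rho(s+x)p(s+x,-1).$$
For Condition B2, note that $p(s,\pm1)a(s,\pm1)=\pm v(s)/\rho(s)$, which gives the first identity. Also $a(s,1)-a(s+x,-1)=1$, which gives the second for $\delta=\pm1$. The case $\delta=0$ is trivial.

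Let $\Lambda$ be the logistic function, and put
$$u_+=\log v(s)-\log v(s+x),\qquad u_-=\log v(s-x)-\log v(s).$$
Then $a(s,1)-a(s,-1)=1+\Lambda(u_+)-\Lambda(u_-)$. Regard $C_0$ of Lemma 4 as a function of $t$. It satisfies $(\log C_0)''\le C_0''/C_0\le1$, so
$$u_+-u_-=k+\log C_0(t+k)+\log C_0(t-k)-2\log C_0(t)\le k+k^2.$$
Since $0\le\Lambda'\le1/4$, we obtain $a(s,1)-a(s,-1)\le L$.

Finally, $S_{i-1}\sim\rho$ by Lemma 1, and therefore
$$4E\,a_i(S_{i-1},\delta_i)^2=4\int v(s)\{a(s,1)-a(s,-1)\}\,ds\le4L\int v(s)\,ds.$$
The definition of $p$ gives $\Pr(\delta_i\ne0)=4\int v(s)\,ds$, which completes the proof. $\square$

*Proof of Lemma 3.* Write $p_\pm$ for the probabilities in (7) and $p_0=1-p_+-p_-$. They satisfy Condition B1 with $h=1$, and $p_\pm\le1/3$. If one of the two exponentials in (7) is at least one, then $p_++p_-\ge1/3$. Otherwise $p_++p_-\ge\frac23e^{-\|x\|^2/2}>1/3$.

We can thus couple the steps by Lemma 5. Given the past of all three walks, each step has the law (7) evaluated at that walk's own state. Each walk on its own is therefore a walk in the sense of Section 3.1.

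Take $a(s,\pm1)=\pm1/2$ and $a(s,0)=(p_--p_+)/(2p_0)$. Condition B2 holds. Since $|p_+-p_-|\le1/3\le p_0$, we have $|a|\le1/2$ and
$$4\sum_\delta p_\delta\,a(s,\delta)^2=p_++p_-+\frac{(p_+-p_-)^2}{p_0}\le p_++p_-+|p_+-p_-|\le\frac23.$$
Let $T_j$ be the sum $\sum_iy_i\delta_i$ for the $j$th walk. Lemma 1 and Hoeffding's lemma [11] give $ET_j=0$ and, for every real $\theta$,
$$ET_j^2\le\tfrac23\|r\|^2+4\|\beta\|^2,\qquad Ee^{\theta T_j}\le e^{\theta^2(\|r\|^2+4\|\beta\|^2)/2}.$$
Since $\sum_iy_iZ_i'=T_1+T_2+T_3$, the claims follow from Minkowski's inequality and from Hölder's inequality with $\theta=3$. $\square$

*Proof of Theorem 1.* Put $r=y-X\beta$ and $\mathcal D=\{i\le n:\delta_i=0\}$, so that
$$\sum_iy_iZ_i=\sum_iy_i\delta_i+\sum_{i\in\mathcal D}y_iZ_i.$$
The main walk does not use the reserve's output. Given the main walk, the reserve therefore runs on a fixed sequence of covariates, and Lemma 3 applies. In particular, the second sum has conditional mean zero. Hence $EZ_i=0$, and the two sums are uncorrelated.

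Let $\eta_i=\Pr(\delta_i=0)\le3h^2/4$. Lemmas 1–3 give
$$\operatorname{var}\Big(\sum_iy_iZ_i\Big)\le\sum_i\{L(1-\eta_i)+6\eta_i\}r_i^2+\Big(\frac4h+36\Big)\|\beta\|^2.$$
The coefficient of $r_i^2$ is at most $L+5\eta_i\le L+15h^2/4=1+\epsilon$. Since $\epsilon=h(1+16h)/4$, we also have
$$\frac4h=\frac1\epsilon+\frac{64}{1+16h}\le\frac1\epsilon+64.$$
Thus $4/h+36\le\lambda$, which proves the variance bound.

For the exponential bound, set $c_i=9r_i^2/2$ if $|r_i|\le1/4$ and $c_i=|r_i|$ otherwise. Use $r_iZ_i\le|r_i|$ for the residuals with $|r_i|>1/4$, and apply Lemma 3 to the rest of the second sum. This gives
$$E\Big[\exp\Big(\sum_{i\in\mathcal D}y_iZ_i\Big)\Bigm|\text{main walk}\Big]\le\exp\Big(18\|\beta\|^2+\sum_ic_i1\{\delta_i=0\}\Big).$$
We now apply (5). Given the state and given $\delta_i\ne0$, the variable $a_i$ has mean zero and takes two values at most $L$ apart. By Hoeffding's lemma and $L\ge1$, the sum over $\delta$ in the $i$th factor of (5) is at most
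$$(1-p_0)e^{L^2r_i^2/2}+p_0e^{c_i}\le e^{L^2r_i^2/2}\big\{1+p_0(e^{c_i-r_i^2/2}-1)\big\},\qquad p_0=p_i(s,0).$$
If $|r_i|\le1/4$, then $e^{c_i-r_i^2/2}-1=e^{4r_i^2}-1\le5r_i^2$. If $|r_i|>1/4$, the inequality $\log(1+z)\ge z-z^2/2$ for $z\ge0$ gives $e^{c_i-r_i^2/2}-1\le|r_i|\le4r_i^2$. Since $p_0\le3h^2/4$, the $i$th factor is at most
$$\exp\{(L^2+15h^2/2)\,r_i^2/2\}\le\exp\{(1+\epsilon)^2r_i^2/2\}.$$
The total coefficient of $\|\beta\|^2$ in the exponent is $2/h+18\le\lambda/2$. $\square$

*Proof of Theorem 2.* For part 1, take $y=(1,0,\ldots,0)$ and $\beta=\theta x_1$ in (1), and minimize over $\theta$. This gives $1\le\{(1+\epsilon)^{-1}+\lambda^{-1}\}^{-1}$, which is the claim.

For part 2, evaluate the trace of $\operatorname{cov}(Z)$ in an orthonormal basis that contains $n^{-1/2}(1,\ldots,1)$. We find
$$n\le\frac1n\operatorname{var}\Big(\sum_iZ_i\Big)+(n-1)(1+\epsilon).$$
Hence the variance is at least $n\{1-(n-1)\epsilon\}\ge n/2\ge1/(4\epsilon)$. $\square$

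## B Proofs of results for unequal allocation and external data

### B.1 Results in Section 4

*Proof of Theorem 3, part 1.* Keep independent copies $j=1,2,\ldots$ of the design of Theorem 1. When subject $i$ arrives, let $J_i$ be the least integer with $2^{J_i}\ge2i$. Round $\pi_i$, independently and without bias, to a neighboring multiple of $2^{-J_i}$. The variance $w_i$ of this rounding is at most $1/(16i^2)$, so $\sum_iw_i<1/6$.

Then proceed through $j=J_i,\ldots,1$. If the current value is an odd multiple of $2^{-j}$, pass $x_i$ to copy $j$, receive a sign $Z_i^{(j)}$, and add $2^{-j}Z_i^{(j)}$. The value stays in $[0,1]$, and after stage $j$ it is a multiple of $2^{1-j}$. Let $A_i\in\{0,1\}$ be the final value.

Let $I_j$ be the set of subjects $i\le n$ passed to copy $j$. It depends only on the initial roundings and on the copies with larger index. Given these, Theorem 1 shows that $M_j=2^{-j}\sum_{i\in I_j}y_iZ_i^{(j)}$ has mean zero. Consequently $EA_i=\pi_i$, and the $M_j$ are uncorrelated with one another and with the initial roundings. Theorem 1 also gives
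$$EM_j^2\le4^{-j}\Big\{(1+\epsilon)\sum_ir_i^2\Pr(i\in I_j)+\lambda\|\beta\|^2\Big\}.$$
The initial roundings contribute $\sum_iw_iy_i^2$ to the variance, and
$$y_i^2\le(1+\epsilon)r_i^2+(1+1/\epsilon)\|\beta\|^2\le(1+\epsilon)r_i^2+\lambda\|\beta\|^2.$$
For a single subject, the same orthogonality gives
$$w_i+\sum_j4^{-j}\Pr(i\in I_j)=\operatorname{var}(A_i)=\pi_i(1-\pi_i).$$
Adding the contributions and using $\sum_j4^{-j}+\sum_iw_i\le1/2$ proves the claim. $\square$

*Proof of Theorem 3, part 2.* Put $\theta_l=\pi_l/(\pi_l+\cdots+\pi_K)$. For $l=1,\ldots,K-1$, let $I_l$ be the set of subjects not assigned to an arm below $l$. An independent copy of the design in part 1 assigns each such subject to arm $l$ with probability $\theta_l$. The remaining subjects receive arm $K$. All stages are completed when the subject arrives, and $\Pr(A_i=l)=\pi_l$.

Let $\bar y_{il}$ be the $\pi$-weighted mean of $y_{il},\ldots,y_{iK}$, and define $\bar r_{il}$ and $\bar\beta_l$ in the same way. Telescoping gives
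$$y_{i,A_i}-\bar y_{i1}=\sum_{l<K}1\{i\in I_l\}\,(1\{A_i=l\}-\theta_l)\,(y_{il}-\bar y_{i,l+1}).$$
Sum over $i$. The stages are uncorrelated, because each has mean zero given the earlier ones. By part 1, stage $l$ has variance at most
$$(1+\epsilon)\sum_i\Pr(i\in I_l)\,\theta_l(1-\theta_l)(r_{il}-\bar r_{i,l+1})^2+\frac\lambda2\|\beta_l-\bar\beta_{l+1}\|^2.$$
The same decomposition applied to $r_{i,A_i}$ shows that the first terms sum over $l$ to $(1+\epsilon)\sum_i\operatorname{var}(r_{i,A_i})$. By convexity, $\|\beta_l-\bar\beta_{l+1}\|\le\max_{l'}\|\beta_l-\beta_{l'}\|$. $\square$

### B.2 Results in Section 5

*Proof of Theorem 4.* Given $\hat\beta$, the $m$ squared residuals are iid and lie in $[0,(b+\|\hat\beta\|)^2]$. By Hoeffding's inequality [11], their expectation is at most $U$ with probability at least $1-\alpha$. This event does not involve $n$ or $\epsilon$. On it, apply Theorem 1 to (2) with $\beta=\hat\beta$, and average over the trial subjects. $\square$

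*Proof of Theorem 5.* Write $R_i=\mu_i-g(W_i)$. By (2),
$$\sqrt n(\hat\psi-E\tau)=\frac1{\sqrt n}\sum_i(\tau_i-E\tau+2Z_iR_i)+\frac2{\sqrt n}\sum_iZ_ig(W_i).$$
By Theorem 1 with $\beta=\beta_n$ and Condition C2, the last term tends to zero in $L^2$.

Let $\mathcal F_i$ be generated by the initial states, the first $i$ subjects, and the random numbers used to assign them. Let $e_i$ be the conditional mean of $Z_i$ given $\mathcal F_{i-1}$ and subject $i$, and put $t_i=hS_{i-1}^\top x_i$. Since $h\le4\epsilon_n$, we may assume $h\le1$. Below, $C$ denotes absolute constants.

By (6), $p(s,1)-p(s,-1)$ is a smooth function of $(t,k)$. It is odd in $t$, is bounded by one in absolute value, and has $t$-derivative $-1/2$ at $(0,0)$. The reserve changes the conditional mean by at most $3h^2/4$. Taylor's theorem for $|t_i|\le1$ and boundedness for $|t_i|>1$ thus give
$$|e_i+t_i/2|\le C(|t_i|^3+h|t_i|+h^2).$$
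Given all subjects, $t_i\sim N(0,h\|x_i\|^2)$ by Lemma 1. Hence
$$E\big(|e_i+t_i/2|\bigm|\text{subjects}\big)\le Ch^{3/2},\qquad E\big(|e_i|\bigm|\text{subjects}\big)\le Ch^{1/2}.\tag{8}$$

Subject $i$ is independent of $\mathcal F_{i-1}$, so Condition C2 gives $E(t_iR_i\mid\mathcal F_{i-1})=0$. Therefore
$$\Delta_i:=E(Z_iR_i\mid\mathcal F_{i-1})=E\{(e_i+t_i/2)R_i\mid\mathcal F_{i-1}\}.$$
By (8), $E|\Delta_i|\le Ch^{3/2}E|R|$. Since $nh^3\to0$, we have $n^{-1/2}\sum_i\Delta_i\to0$ in $L^1$.

The variables $\xi_i=\tau_i-E\tau+2Z_iR_i-2\Delta_i$ are martingale differences, with
$$E(\xi_i^2\mid\mathcal F_{i-1})=\operatorname{var}(\tau)+4ER^2+4E\{e_iR_i(\tau_i-E\tau)\mid\mathcal F_{i-1}\}-4\Delta_i^2.$$
The last two terms tend to zero in $L^1$, uniformly in $i$, by (8) and $|\Delta_i|\le E|R|$. The Lindeberg condition holds because $|\xi_i|\le|\tau_i-E\tau|+2|R_i|+2E|R|$, and these bounds are iid and square integrable. The martingale central limit theorem [9, Corollary 3.1] gives the stated limit.

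If one feature equals a constant $c\ne0$, Theorem 1 gives $E(\sum_iZ_i)^2\le\lambda/c^2=o(n)$. The difference in means then differs from $\hat\psi$ by $O_P(|\sum_iZ_i|/n)=o_P(n^{-1/2})$. $\square$

## C Pseudocode for the design

**Input:** $\epsilon>0$, and covariate vectors in the unit ball of $\mathbb R^d$, arriving one at a time.

1. Set $h=(\sqrt{1+256\epsilon}-1)/32$.
2. Independently draw $S\sim N(0,h^{-1}I_d)$ and $S^{(1)},S^{(2)},S^{(3)}\sim N(0,I_d)$.
3. For each arriving subject with covariate vector $x$:
   1. Compute $t=hS^\top x$ and $k=h\|x\|^2$, and draw $\delta\in\{-1,0,1\}$ according to (6).
   2. If $\delta\ne0$, assign $Z=\delta$ and replace $S$ by $S+\delta x$.
   3. If $\delta=0$, evaluate (7) at each $S^{(j)}$ and draw $(\delta^{(1)},\delta^{(2)},\delta^{(3)})$ as in Lemma 5. Assign $Z=\delta^{(1)}+\delta^{(2)}+\delta^{(3)}$, and replace each $S^{(j)}$ by $S^{(j)}+\delta^{(j)}x$.
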